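\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\B}{\mathbb{B}^n}
\newcommand{\Rp}{\mathbb{R}^n_+}
\newcommand{\G}{\mathcal{G}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Q}{\mathcal{Q}}

\begin{document}

\title[Extremals of the high order HSM inequalities]{Critical dimensions and uniqueness of extremals for the high order Hardy-Sobolev-Maz'ya inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the extremals of the critical $k$-th order Hardy-Sobolev-Maz'ya inequality on the half space $\Rp$ for all $n>2k$. If $n<4k$, the best constant equals the Sobolev constant and is not attained. If $n\ge4k$, an extremal exists, is unique up to the symmetries of the inequality, and is nondegenerate, and a sharp stability estimate holds. A recent theorem of Lu and Tao asserts existence for all $n\ge2k+2$. Our results show that it fails for $2k+2\le n<4k$, and strengthen it to a classification for $n\geq 4k$. More generally, for $\alpha\le\prod_{i=1}^k\frac{(2i-1)^2}{4}$, the Brezis-Nirenberg equation
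$$P_ku-\alpha u=u^{\frac{n+2k}{n-2k}}$$
for the GJMS operator on the hyperbolic space has a positive finite energy solution if and only if $n\ge4k$ and $\alpha>0$, and this solution is unique up to isometries. This extends the critical case of the Mancini-Sandeep theorem to every order.
\end{abstract}

\maketitle

\section{Introduction}

Let $k\ge1$ and $n>2k$ be integers, and put
$$p=\frac{2n}{n-2k},\qquad q=p-1,\qquad \Lambda=\prod_{i=1}^k\frac{(2i-1)^2}{4}.$$
The critical Hardy-Sobolev-Maz'ya (HSM) inequality states that, for $u\in C_c^\infty(\Rp)$,
\begin{equation}\label{HSM}
\int_{\Rp}|\nabla^ku|^2dx-\Lambda\int_{\Rp}\frac{u^2}{x_1^{2k}}dx\ge C_{n,k}\Big(\int_{\Rp}|u|^pdx\Big)^{2/p},
\end{equation}
with a best constant $C_{n,k}>0$. It is due to Maz'ya \cite{Mazya} for $k=1$ and to Lu and Yang \cite{LY19} for $k\ge2$. By conformal covariance it is the case $\alpha=\Lambda$ of the Poincar\'e-Sobolev inequality for the GJMS operator $P_k$ on the hyperbolic space $\B$:
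\begin{equation}\label{PS}
\|u\|_\alpha^2:=\int_{\B}(P_ku-\alpha u)u\,dV\ge C_\alpha\Big(\int_{\B}|u|^pdV\Big)^{2/p}.
\end{equation}
Here $\alpha\le\Lambda$ and $C_\alpha$ is the best constant, so that $C_\Lambda=C_{n,k}$, while $C_0$ is the Sobolev constant $S_{n,k}$ of $\mathbb R^n$. Extremals are sought in the completion $H_\alpha$ of $C_c^\infty(\B)$ under $\|\cdot\|_\alpha$.

For $k=1$ the extremal problem is solved. Benguria, Frank and Loss \cite{BFL} proved that $C_{3,1}=S_{3,1}$ and that this constant is not attained. For $n\ge4$, Tertikas and Tintarev \cite{TT} found an extremal, and Mancini and Sandeep \cite{MS} proved its uniqueness. For $k\ge2$, Lu and Yang \cite{LY22} proved that $C_{n,k}=S_{n,k}$ if $n=2k+1$ and that $C_{n,k}<S_{n,k}$ if $n\ge4k$. They also asserted the strict inequality for $2k+2\le n<4k$. Relying on this, Lu and Tao \cite[Theorems 1.1 and 1.2]{LT} stated that \eqref{HSM} has a symmetric extremal whenever $n\ge2k+2$. To our knowledge, uniqueness has not been proved for any $k\ge2$.

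Our main theorem shows that the dividing dimension is $4k$, and identifies all extremals.

\begin{theorem}\label{main}
Let $0<\alpha\le\Lambda$.
\begin{enumerate}
\item[(i)] If $2k<n<4k$, then $C_\alpha=S_{n,k}$, and \eqref{PS} has no extremal in $H_\alpha$.
\item[(ii)] If $n\ge4k$, then $C_\alpha<S_{n,k}$. There is a smooth, positive, radially decreasing $U\in H_\alpha$ with $P_kU-\alpha U=U^q$ such that the extremals of \eqref{PS} are exactly the functions $cU_a$, $c\ne0$, $a\in\B$. Here $U_a(x)=U(\rho(x,a))$ and $\rho$ is the geodesic distance.
\end{enumerate}
\end{theorem}

The dimensions in (i) are the critical dimensions of Pucci and Serrin \cite{PS}. The proof rests on three observations. First, $P_k-\alpha$ is a product of $k$ second order operators with \emph{real} coefficients. (The factorization in \cite{LLY,LT} allows complex roots, but these never occur for $0\le\alpha\le\Lambda$.) Hence its inverse preserves monotonicity of the quotient of two radial functions. Second, the integral in the Pohozaev identity diverges, but a gap between the first two roots allows us to renormalize it. For $\alpha=\Lambda$ the result is that a positive solution $u$, which is necessarily radial, satisfies
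\begin{equation}\label{intro}
\int_0^\infty\big(\tilde u(\rho)^2-\tilde u(\infty)^2\big)\cosh\rho\,d\rho=0,\qquad \tilde u=(\sinh\rho)^{\frac{n-1}2}u.
\end{equation}
Third, if $n<4k$ the factorization forces $\tilde u$ to increase, which contradicts \eqref{intro}. If $n\ge4k$, a monotone iteration produces one solution $v$ such that $u/v$ is monotone for every positive radial solution $u$, and \eqref{intro} then gives $u=v$.

Several ingredients are borrowed. Preservation of monotone quotients is a form of total positivity \cite{Karlin}. Combining a Pohozaev identity with a comparison of two solutions is classical for second order equations \cite{KL,MS}, and oscillation properties were used to prove nondegeneracy for nonlocal equations in \cite{FL}. That $C_{n,k}<S_{n,k}$ implies attainment is the substance of \cite{LT}; see \cite{HLT} for product spaces. We include a short proof, which starts from the duality of extremizing sequences used in \cite{LT}.

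\medskip
In the half space model, the map $u\mapsto x_1^{k-n/2}u$ turns \eqref{PS} with $\alpha=\Lambda$ into \eqref{HSM}. So Theorem \ref{main} contains the following result.

\begin{theorem}\label{half}
If $2k<n<4k$, then $C_{n,k}=S_{n,k}$, and \eqref{HSM} has no extremal in the completion of $C_c^\infty(\Rp)$ under its left-hand side. If $n\ge4k$, the extremals in that space are exactly
$$c\,x_1^{k-\frac n2}\,U\Big(\operatorname{arcosh}\Big(1+\frac{|x-a|^2}{2a_1x_1}\Big)\Big),\qquad c\ne0,\ a\in\Rp,$$
where $U$ is the profile in Theorem \ref{main} for $\alpha=\Lambda$.
\end{theorem}

The classification is not restricted to minimizers. Consider the Brezis-Nirenberg equation \cite{BN} on the entire hyperbolic space,
\begin{equation}\label{BN}
P_ku-\alpha u=|u|^{q-1}u,\qquad u\in H_\alpha,
\end{equation}
which was studied for $k\geq2$ by Li, Lu and Yang \cite{LLY}. By a \emph{positive solution} we mean a weak solution $u\ge0$, $u\not\equiv0$. The case $k=1$ of the next theorem is in \cite{MS}.

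\begin{theorem}\label{class}
Let $\alpha\le\Lambda$. Equation \eqref{BN} has a positive solution if and only if $n\ge4k$ and $\alpha>0$. In that case the positive solutions are exactly the functions $U_a$, $a\in\B$.
\end{theorem}

Finally, we prove nondegeneracy and stability in the sense of Bianchi and Egnell \cite{BE}. For $k=1$, see \cite{GS} and \cite{BGKM,LSW}, respectively.

\begin{theorem}\label{stab}
Let $n\ge4k$ and $0<\alpha\le\Lambda$. The solutions $\phi\in H_\alpha$ of
\begin{equation}\label{lin}
P_k\phi-\alpha\phi=qU^{q-1}\phi
\end{equation}
are exactly the functions $Z_e=U'(\rho)\,e\cdot x/|x|$, $e\in\mathbb R^n$. Moreover, there is $\kappa=\kappa(n,k,\alpha)>0$ such that, for all $u\in H_\alpha$,
$$\kappa\, d(u)^2\le\|u\|_\alpha^2-C_\alpha\|u\|_p^2\le d(u)^2,\qquad d(u)=\inf_{c\in\mathbb R,\,a\in\B}\|u-cU_a\|_\alpha.$$
\end{theorem}

\begin{remark}
For $2k+2\le n<4k$, Theorem \ref{main} contradicts \cite[Theorems 1.1 and 1.2]{LT} and the strict inequality on which they depend. That inequality is drawn from an explicit threshold for $\alpha$ in \cite[Theorem 1.7(2)]{LY22} (arXiv numbering), in which a power of $2$ appears to be misplaced. We record two checks, which are not used in our proofs.

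For $(n,k)=(6,2)$ the stated threshold is $\frac14$, which is below $\Lambda=\frac9{16}$. The usual test function in the unit ball has outer profile $w=|x|^{-2}-2+|x|^2$, and $\Delta^2|x|^{-2}=16\pi^3\delta$. To leading order it loses $2\cdot16\pi^3$ and gains $\alpha\int_{|x|<1}16(1-|x|^2)^{-4}w^2dx=8\pi^3\alpha$. This gives the threshold $4$, which is above $\Lambda$.

For $(n,k)=(7,2)$ the Green's function of $P_2-\Lambda$ is
$$\frac1{40\pi^3}\Big(\frac1{\sinh\rho}\frac{d}{d\rho}\Big)^3\Big(\rho+\frac{e^{-z\rho}}z\Big),\qquad z=\sqrt{5/2}.$$
The constant term of its expansion at $\rho=0$, that is, its mass, equals $(z^2-1)(z^2-4)/(240\pi^3z)$. It is negative, as one expects when there is no extremal.
\end{remark}

The subcritical existence theorems of \cite{LT} are not affected by our results. We do not address uniqueness for subcritical exponents.

\section{Preliminaries on the hyperbolic space}

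Unless stated otherwise, $0\le\alpha\le\Lambda$, and integrals and norms are taken over $\B$ with respect to $dV$. We write
$$\nu=\frac{n-1}2,\qquad\beta=\frac{n-2k}2=\frac np,\qquad A=P_k-\alpha .$$

\subsection{The ball model and the GJMS operators}
The space $\B$ is the unit ball with the metric $\Omega^2|dx|^2$, where $\Omega=2/(1-|x|^2)$. We regard radial functions as functions of $\rho=\rho(x,0)$. For these, $dV=\omega\sinh^{n-1}\rho\,d\rho$ with $\omega=|\mathbb S^{n-1}|$, and $\Delta_{\mathbb H}=\partial_\rho^2+(n-1)\coth\rho\,\partial_\rho$. We put $B_R=\{\rho<R\}$ and $L=-\Delta_{\mathbb H}-\nu^2$. Then (see \cite{LY19,LY22})
\begin{equation}\label{cov}
P_k=\prod_{j=1}^k\big(L+(j-\tfrac12)^2\big)=\Omega^{-\beta-2k}(-\Delta)^k\,\Omega^{\beta}.
\end{equation}
By \cite{Mazya,LY19}, $H_\alpha$ embeds continuously in $L^r$ for $2<r\le p$. Since $A$ maps $H_\alpha$ boundedly into $H^{-k}_{loc}$, interior elliptic estimates show that $H_\alpha$ also embeds continuously in $H^k_{loc}$.

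The Euclidean dilation field is $X=x\cdot\nabla=\sinh\rho\,\partial_\rho$, and its hyperbolic divergence is $n\cosh\rho$. Put
$$D=X+\beta\cosh\rho,$$
whose formal adjoint is $D^*=-(D+2k\cosh\rho)$. We have $(X+b)\Omega^b=\Omega^b(X+b\cosh\rho)$ for every $b$, and $(-\Delta)^k(X+\beta)=(X+\beta+2k)(-\Delta)^k$. Hence \eqref{cov} gives $P_kD+D^*P_k=0$, that is,
\begin{equation}\label{comm}
AD+D^*A=2k\alpha\cosh\rho .
\end{equation}

\subsection{A real factorization}

\begin{lemma}\label{roots}
We have $A=\prod_{j=1}^k(L+z_j^2)$ with real numbers $z_1<\dots<z_k$ satisfying
$$0\le z_1\le\tfrac12,\qquad \tfrac32\le z_j\le2(j-1)\quad(2\le j\le k).$$
Moreover, $z_1=\frac12$ if and only if $\alpha=0$.
\end{lemma}

\begin{proof}
The polynomial $F(z)=\prod_{j=1}^k((j-\frac12)^2-z^2)$ satisfies $F(0)=\Lambda$ and
$$F(z+1)=-\frac{k+\frac12+z}{k-\frac12-z}\,F(z).$$
So $F(m)>\Lambda$ for even integers $2\le m\le k$. Also $F(j-\frac12)=0$ for $1\le j\le k$. Therefore $F-\alpha$ has a root $z_1\in[0,\frac12]$, a root $z_j\in[j-\frac12,j)$ for each even $j\le k$, and a root $z_j\in(j-1,j-\frac12]$ for each odd $j$ with $3\le j\le k$. These roots are distinct, so $F(z)-\alpha=\prod_j(z_j^2-z^2)$. All the claims follow.
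\end{proof}

\subsection{Green's functions}
For $z\ge0$, let $G_z(\rho)$ be the kernel of $R_z=(L+z^2)^{-1}$, and let $\varphi_z$ be the smooth radial solution of $(L+z^2)\varphi_z=0$ with $\varphi_z(0)=1$. We use the following standard facts; see \cite{Helgason} and \cite[Section 3]{LY22}. The function $G_z$ is positive and decreasing. It equals $e^{-(\nu+z)\rho}$ times a convergent power series in $e^{-2\rho}$ with positive constant term. We have $0<\varphi_z\le C(1+\rho)e^{(z-\nu)\rho}$. The function $\varphi_0$ is decreasing and comparable to $(1+\rho)e^{-\nu\rho}$, so $\varphi_0\in L^r$ for all $r>2$. The Wronskian $G_z'\varphi_z-G_z\varphi_z'$ is negative. For continuous radial $f$ for which the integrals converge,
\begin{equation}\label{radial}
\begin{gathered}
R_zf=G_za_f+\varphi_zb_f,\qquad (R_zf)'=G_z'a_f+\varphi_z'b_f,\\
a_f(\rho)=\int_{B_\rho}\varphi_zf\,dV,\qquad b_f(\rho)=\int_{\B\setminus B_\rho}G_zf\,dV.
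\end{gathered}
\end{equation}

By Lemma \ref{roots}, the inverse of $A$ is $\G=R_{z_1}\cdots R_{z_k}$. Its kernel $G$ is positive and decreasing, because convolution preserves these properties \cite{LLY}. By the resolvent identity, $G$ is a linear combination of the $G_{z_j}$. So it is $O(e^{-\nu\rho})$ at infinity, and it is analytic, hence strictly decreasing. For $f\in L^{p'}$ we have
\begin{equation}\label{dual}
\G f\in H_\alpha,\qquad\langle\G f,v\rangle_\alpha=\int fv\quad(v\in H_\alpha),\qquad\|\G f\|_p\le C_\alpha^{-1}\|f\|_{p'}.
\end{equation}
This is clear for $\alpha<\Lambda$, and follows for $\alpha=\Lambda$ by letting $\alpha\uparrow\Lambda$.

\subsection{Two convolution inequalities}
Let $c_{n,k}|x|^{2k-n}$ be the fundamental solution of $(-\Delta)^k$, and put $I(\rho)=c_{n,k}(2\sinh\frac\rho2)^{2k-n}$. Since $2\sinh\frac{\rho(x,y)}2=|x-y|\sqrt{\Omega(x)\Omega(y)}$, Lieb's sharp Hardy-Littlewood-Sobolev inequality \cite{Lieb} gives
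\begin{equation}\label{HLS}
\int f\,(I*f)\le S_{n,k}^{-1}\|f\|_{p'}^2 .
\end{equation}
For radial $f$ we have $\varphi_0*f=\varphi_0\int f\varphi_0$. So the Riesz rearrangement inequality on $\B$ \cite{Baernstein} yields $\int g\,(\varphi_0*f)\le\int g^*\varphi_0\int f^*\varphi_0$, where $f^*$ is the radially decreasing rearrangement of $|f|$. Hence
\begin{equation}\label{KS}
\|\varphi_0*f\|_r\le\|\varphi_0\|_r\|\varphi_0\|_p\|f\|_{p'}\qquad(r>2).
\end{equation}
Finally, $G$ is a fundamental solution of an elliptic operator with the principal symbol of $(-\Delta_{\mathbb H})^k$, so $G/I\to1$ as $\rho\to0$. Thus for every $\varepsilon>0$ there is $M_\varepsilon$ with
\begin{equation}\label{split}
G\le(1+\varepsilon)I+M_\varepsilon\varphi_0 .
\end{equation}

\section{The proof of Theorem \ref{main}}

The proof has four steps. Subsection \ref{s1} gives compactness of minimizing sequences when $C_\alpha<S_{n,k}$. Subsection \ref{s2} shows that positive solutions are radial and satisfy a renormalized Pohozaev identity. From this identity we obtain nonexistence for $n<4k$ in Subsection \ref{s3}, and uniqueness in Subsection \ref{s4}.

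\subsection{Compactness below the Sobolev constant}\label{s1}

\begin{proposition}\label{compact}
Every extremal of \eqref{PS} is a multiple of a positive solution of \eqref{BN}. If $C_\alpha<S_{n,k}$, then every sequence with $\|u_m\|_p=1$ and $\|u_m\|_\alpha^2\to C_\alpha$ has a subsequence which, after composition with isometries, converges in $H_\alpha$ to an extremal.
\end{proposition}

\begin{proof}
Let $u$ be an extremal with $\|u\|_p=1$, and let $f=|u|^{q-1}u$. Then $u=C_\alpha\G f$, and
$$C_\alpha^{-1}=\int f\,\G f\le\int|f|\,\G|f|\le C_\alpha^{-1}.$$
Since $G>0$, the function $f$ does not change sign. This proves the first claim.

Now put $f_m=|u_m|^{q-1}u_m$. From $1=\langle\G f_m,u_m\rangle_\alpha\le\|\G f_m\|_\alpha\|u_m\|_\alpha$ we get
$$\liminf_{m\to\infty}\int f_m\,\G f_m\ge C_\alpha^{-1}>S_{n,k}^{-1}.$$
By \eqref{HLS} and \eqref{split} with small $\varepsilon$, the norms $\|\varphi_0*|f_m|\|_p$ stay away from zero. By \eqref{KS} with $2<r<p$ and interpolation, so do the norms $\|\varphi_0*|f_m|\|_\infty$. After composing with isometries we may therefore assume that $\int\varphi_0|u_m|^q\ge\delta>0$.

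Along a subsequence, $u_m\to u$ weakly in $H_\alpha$ and almost everywhere. Then $|u_m|^q\rightharpoonup|u|^q$ in $L^{p'}$. As $\varphi_0\in L^p$, we get $t:=\|u\|_p^p>0$. By the Brezis-Lieb lemma \cite{BL},
$$C_\alpha=\|u\|_\alpha^2+\lim_{m\to\infty}\|u_m-u\|_\alpha^2\ge C_\alpha\big(t^{2/p}+(1-t)^{2/p}\big).$$
Hence $t=1$ and $\|u_m-u\|_\alpha\to0$.
\end{proof}

\subsection{Symmetry and a renormalized Pohozaev identity}\label{s2}
Let $\C$ be the space of continuous radial functions that are $O(e^{-(\nu+3/2)\rho})$. Put $\gamma=\nu+z_1$. For radial $u$ we write
$$\tilde u=u\sinh^\gamma\rho,\qquad u_\infty=\lim_{\rho\to\infty}\tilde u(\rho).$$
If $\alpha>0$, then $2z_1<1$, and we define
$$\Q(u,v)=\omega\int_0^\infty(\tilde u\tilde v-u_\infty v_\infty)\sinh^{-2z_1}\rho\,\cosh\rho\,d\rho .$$
This bilinear form is the finite part of $\int uv\cosh\rho\,dV$.

\begin{proposition}\label{poho}
Let $u$ be a positive solution of \eqref{BN}. After an isometry, $u$ is smooth, strictly positive, radial and nonincreasing. Moreover $u^q\in\C$ and $0<u_\infty<\infty$. If $\alpha>0$, then $\Q(u,u)=0$.
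\end{proposition}

We need two lemmas.

\begin{lemma}\label{asym}
Let $f\in\C$. Put $u_{k+1}=f$ and $u_j=R_{z_j}u_{j+1}$, so that $u:=u_1=\G f$. For $2\le j\le k$, the functions $u_j$ and $u_j'$ are $O(e^{-(\nu+5/4)\rho})$. The limit $u_\infty$ exists, it is positive if $f>0$, and as $\rho\to\infty$,
\begin{equation}\label{expansion}
u^{(i)}=(-\gamma)^iu_\infty\sinh^{-\gamma}\rho+O(e^{-(\nu+5/4)\rho}),\qquad0\le i\le2k.
\end{equation}
\end{lemma}

\begin{proof}
Call a function \emph{small} if it is $O(e^{-b\rho})$ at infinity for every $b<\nu+\frac32$. If $g$ is small and $z\ge\frac32$, then \eqref{radial} shows that $R_zg$ and $(R_zg)'$ are small. The equation $(L+z_j^2)u_j=u_{j+1}$ then shows inductively that, for $j\ge2$, the derivatives of $u_j$ of order at most $2(k-j+1)$ are small. For $z=z_1$ we write \eqref{radial} as
$$u-G_z\int_{\B}\varphi_zu_2\,dV=\varphi_z\int_{\B\setminus B_\rho}G_zu_2\,dV-G_z\int_{\B\setminus B_\rho}\varphi_zu_2\,dV .$$
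The right-hand side and its first derivative are small, because $z_1\leq\frac12$. It solves $(L+z_1^2)w=u_2$ for $\rho>0$, so its derivatives up to order $2k$ are small too. The expansion of $G_{z_1}$ now gives \eqref{expansion}, with $u_\infty$ a positive multiple of $\int\varphi_{z_1}u_2$.
\end{proof}

\begin{lemma}\label{green}
Let $\alpha>0$, let $f,g\in\C$ be smooth, and put $u=\G f$, $v=\G g$. Then
$$\int(f\,Dv+g\,Du)\,dV=2k\alpha\,\Q(u,v),$$
and both sides converge absolutely.
\end{lemma}

\begin{proof}
By \eqref{expansion}, both integrands are $O(e^{-\rho/4})$ at infinity with respect to $d\rho$. We integrate by parts in $B_R$ and use \eqref{comm}. This gives
\begin{multline}\label{parts}
\int_{B_R}(Au\,Dv+Av\,Du)\,dV-2k\alpha\int_{B_R}uv\cosh\rho\,dV\\
=\sinh^nR\sum_{i,j\le2k}c_{ij}(\coth R)\,u^{(i)}(R)\,v^{(j)}(R)
\end{multline}
with certain polynomials $c_{ij}$. Indeed, the coefficients of $L$ and of $(\sinh\rho)^{-1}D$ are polynomials in $\coth\rho$, and such polynomials are stable under differentiation.

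Since $n=2\nu+1$ and $\gamma\ge\nu$, \eqref{expansion} shows that the right-hand side of \eqref{parts} equals $c\sinh^{1-2z_1}R+O(e^{-R/4})$ for some constant $c$. On the other hand,
$$\int_{B_R}uv\cosh\rho\,dV=\Q(u,v)+\frac{\omega\,u_\infty v_\infty}{1-2z_1}\sinh^{1-2z_1}R+o(1).$$
As $\sinh^{1-2z_1}R\to\infty$, its multiples in \eqref{parts} must cancel. The remaining terms give the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{poho}]
By \eqref{dual}, $u=\G(u^q)>0$. Recall the Brezis-Kato type regularity theorem: an $H^k_{loc}$ solution of $(-\Delta)^kw=Vw$ with $V\in L^{n/2k}_{loc}$ lies in $L^r_{loc}$ for all $r<\infty$ (see, for example, \cite{Mazumdar}). We apply it to $w=\Omega^\beta u$. Elliptic bootstrapping then shows that $u$ is smooth.

For the symmetry we move planes in integral form, as in \cite{CLO,LLY}. Fix a unit speed geodesic. Let $\Pi_t$ be the hyperplane orthogonal to it at time $t$, let $x^t$ be the reflection of $x$ in $\Pi_t$, and put $u_t(x)=u(x^t)$ and $\Sigma_t=\bigcup_{s>t}\Pi_s$. For $x\in\Sigma_t$,
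\begin{equation}\label{reflect}
u(x)-u_t(x)=\int_{\Sigma_t}K_t(x,y)\big(u^q-u_t^q\big)(y)\,dV_y,
\end{equation}
where $K_t(x,y)=G(\rho(x,y))-G(\rho(x,y^t))>0$. Let $N_t=\{x\in\Sigma_t:u>u_t\}$. By \eqref{dual} and H\"older's inequality,
$$\|u-u_t\|_{L^p(N_t)}\le qC_\alpha^{-1}\|u\|_{L^p(N_t)}^{q-1}\|u-u_t\|_{L^p(N_t)}.$$
So $N_t$ is empty whenever $\|u\|_{L^p(N_t)}$ is small enough, in particular for large $t$.

Let $t_0$ be the infimum of those $t$ for which $N_s$ is empty for all $s\ge t$. It is finite, since otherwise $\|u\|_{L^p(\Sigma_t)}\le\|u\|_{L^p(\B\setminus\Sigma_t)}\to0$ as $t\to-\infty$. Suppose that $u\not\equiv u_{t_0}$. Then \eqref{reflect} gives $u<u_{t_0}$ in $\Sigma_{t_0}$. So $\|u\|_{L^p(N_t)}\to0$ as $t\uparrow t_0$, by dominated convergence, and this contradicts the choice of $t_0$. Hence $u\equiv u_{t_0}$.

Since $0\neq u\in L^p$, the group of isometries preserving $u$ has bounded orbits. It therefore fixes a point, which we take to be $0$. For every geodesic through $0$, the hyperplane $\Pi_{t_0}$ must contain $0$. Thus $u$ is radial and nonincreasing.

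For $2<r\le p$ we have $u(\rho)^r\int_{B_\rho}dV\le\|u\|_r^r$. So $u=O(e^{-b\rho})$ for every $b<\nu$. Since $q\nu>\nu+2$, we obtain $u^q\in\C$, and Lemma \ref{asym} gives $0<u_\infty<\infty$. Finally, $u^qDu=\frac1p\operatorname{div}(u^pX)$ has integral zero, because $p\nu>n$. For $\alpha>0$, Lemma \ref{green} now yields $\Q(u,u)=0$.
\end{proof}

\subsection{Nonexistence for $n<4k$}\label{s3}

\begin{proposition}\label{none}
Let $2k<n<4k$. If $f\in\C$ is positive and $u=\G f$, then $\tilde u$ is nondecreasing. Consequently, \eqref{BN} has no positive solution for $0<\alpha\le\Lambda$.
\end{proposition}

\begin{proof}
Let $u_j>0$ be as in Lemma \ref{asym}. For $1\le j\le k+1$ put
$$d_j=z_1+2(j-1),\qquad E_j=(\sinh\rho)^{-\nu-d_j},\qquad w_j=u_j/E_j ,$$
so that $w_1=\tilde u$. For $j\le k$, direct differentiation gives $(L+z_j^2)E_j=m_jE_{j+1}$, where
$$m_j(\rho)=(\nu+d_j)(\nu-d_j-1)-(d_j^2-z_j^2)\sinh^2\rho .$$
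By Lemma \ref{roots}, $z_j\le d_j$, so each $m_j$ is nonincreasing. The hypothesis $n<4k$ means that $\nu\le2k-1$. Since $d_k\ge2k-2$, it follows that $m_k\le0$.

Consider the Wronskian
$$W_j=\sinh^{n-1}\rho\,(u_j'E_j-u_jE_j')=\sinh^{n-1}\rho\;E_j^2\,w_j'.$$
It is positive near $0$, because $u_j$ is positive and $C^1$ on $[0,\infty)$. It tends to $0$ at infinity, by Lemma \ref{asym}. Its derivative is
$$W_j'=\sinh^{n-1}\rho\;u_jE_{j+1}\Big(m_j-\frac{w_{j+1}}{w_j}\Big).$$

We prove by downward induction that $W_j\ge0$. For $j=k$ we have $W_k'<0$, so $W_k>0$. Now let $j<k$ and assume that $w_{j+1}$ is nondecreasing. Suppose that $(r,s)$ is a component of $\{W_j<0\}$, where $0<r<s\le\infty$. Then $W_j(r)=0$ and $W_j'(r)\le0$. On $(r,s)$ the function $w_j$ is strictly decreasing, and hence so is $m_j-w_{j+1}/w_j$. Thus $W_j'<0$ on $(r,s)$. This is impossible, since $W_j\to0$ at $s$. The induction is complete, and $\tilde u=w_1$ is nondecreasing.

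If $u$ is a positive solution, we center it as in Proposition \ref{poho} and take $f=u^q$. Then $\tilde u$ increases from $0$ to $u_\infty>0$. So $\Q(u,u)<0$, which contradicts Proposition \ref{poho}.
\end{proof}

\subsection{Uniqueness}\label{s4}

\begin{proposition}\label{unique}
For $0<\alpha\le\Lambda$, equation \eqref{BN} has at most one positive solution up to isometries.
\end{proposition}

The proof uses the following monotonicity property of $\G$.

\begin{lemma}\label{ratio}
Let $f,g\in\C$ with $g>0$. Then $\G g/\varphi_{z_1}$ is decreasing. If $f/g$ is nonincreasing, then so is $\G f/\G g$.
\end{lemma}

\begin{proof}
It suffices to consider a single factor $R_z$ of $\G$; all integrals converge by Lemma \ref{asym}. By \eqref{radial}, $(R_zg/\varphi_z)'=a_g\,(G_z/\varphi_z)'<0$. Also
$$(R_zf)'R_zg-R_zf\,(R_zg)'=(G_z'\varphi_z-G_z\varphi_z')(a_fb_g-b_fa_g).$$
At a given $\rho$, put $t=f(\rho)/g(\rho)$. Then $a_f\ge ta_g$ and $b_f\le tb_g$. So $a_fb_g-b_fa_g\ge0$, and the right-hand side is nonpositive.
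\end{proof}

\begin{proof}[Proof of Proposition \ref{unique}]
Let $u$ be a positive solution, centered as in Proposition \ref{poho}. Define, independently of $u$,
$$v_0=\varphi_{z_1},\qquad v_{m+1}=\frac{\G(v_m^q)}{\G(v_m^q)(0)}.$$
Since $\nu-z_1>\frac{n-2}2$ and $q\ge\frac{n+2}{n-2}$, we have $v_0^q\in\C$ and $v_0\in L^p$. By the first part of Lemma \ref{ratio}, $v_1/v_0$ and $u/v_0$ are decreasing. By the second part and induction, $v_{m+1}/v_m$ and $u/v_m$ are nonincreasing for all $m$. As $v_m(0)=1$, this gives
$$u/u(0)\le v_{m+1}\le v_m\le v_0 ,$$
which also keeps each $v_m^q$ in $\C$ during the induction.

So $v_m$ decreases to a positive function $w\in L^p$. By dominated convergence, $w=\mu\,\G(w^q)$ with a constant $\mu>0$. By \eqref{dual}, $v=\mu^{1/(q-1)}w$ is a positive radial solution of \eqref{BN}. It does not depend on $u$. The quotient $u/v$ is nonincreasing with limit $c=u_\infty/v_\infty$, so $u\ge cv$. By Proposition \ref{poho},
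$$0=\Q(u,u)-c^2\Q(v,v)=\int(u^2-c^2v^2)\cosh\rho\,dV.$$
Hence $u=cv$, and the equation forces $c=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $C_\alpha\le C_0=S_{n,k}$. If $n<4k$, there is no positive solution by Proposition \ref{none}. So Proposition \ref{compact} shows that there is no extremal and that $C_\alpha=S_{n,k}$.

Let $n\ge4k$. We recall the classical test function argument. Put
$$w_\varepsilon(x)=\eta(x)\Big(\frac{\varepsilon}{\varepsilon^2+|x|^2}\Big)^\beta,$$
where $\eta\in C_c^\infty(\B)$ equals $1$ near $0$. Its Euclidean Sobolev quotient is $S_{n,k}+O(\varepsilon^{n-2k})$. The integral $\int\Omega^{2k}w_\varepsilon^2dx$ is at least $c\varepsilon^{2k}$ if $n>4k$, and at least $c\varepsilon^{2k}|\log\varepsilon|$ if $n=4k$. Testing \eqref{PS} with $\Omega^{-\beta}w_\varepsilon$ therefore gives $C_\alpha<S_{n,k}$. Now (ii) follows from Propositions \ref{compact}, \ref{poho} and \ref{unique}.
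\end{proof}

\section{The proof of Theorem \ref{class}}

For $\alpha>0$ the theorem follows from Theorem \ref{main} and Propositions \ref{none} and \ref{unique}. Let $\alpha\le0$, and suppose that $u$ is a positive solution. Then $H_\alpha=H_0\subset L^2$. The function $w=\Omega^\beta u$ is a critical point of
$$J(w)=\int_{|x|<1}\Big(\frac12|\nabla^kw|^2+\frac{|\alpha|}2\Omega^{2k}w^2-\frac1p|w|^p\Big)dx$$
on the Sobolev space $W^{k,2}_0$ of the Euclidean unit ball. Extend $w$ by zero. For $\tau>1$ put $w_\tau(x)=\tau^\beta w(\tau x)$ and $\psi=w_\tau-w$. The first and last terms of $J$ are dilation invariant, and $\Omega$ is radially increasing. Hence
$$J(w_\tau)-J(w)\le-\frac{|\alpha|}2(1-\tau^{-2k})\|u\|_2^2 .$$
On the other hand $J'(w)=0$, and $w^{p-2}$ is the sum of a bounded function and a function of small $L^{n/2k}$ norm. So for $\tau$ near $1$,
\begin{align*}
J(w_\tau)-J(w)&\ge\frac12\int|\nabla^k\psi|^2dx-C\int\big(w^{p-2}\psi^2+|\psi|^p\big)dx\\
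&\ge\frac14\int|\nabla^k\psi|^2dx-C'\int\psi^2dx .
\end{align*}
Since $w\in W_0^{1,2}$, we have $\int\psi^2dx=O((\tau-1)^2)$. Therefore
$$\frac14\int|\nabla^k\psi|^2dx+\frac{|\alpha|}2(1-\tau^{-2k})\|u\|_2^2=O((\tau-1)^2).$$

If $\alpha<0$, this forces $u=0$. If $\alpha=0$, it shows that $\psi/(\tau-1)$ is bounded in $W_0^{k,2}$. Its distributional limit is $\Omega^\beta Du$, so $Du\in H_0\subset L^2$. But we may assume that $u$ is centered as in Proposition \ref{poho}, and here $\gamma=\frac n2$. Then \eqref{expansion} gives $Du\sim-ku_\infty\sinh^{1-n/2}\rho$, which is not in $L^2$. This contradiction completes the proof. \qed

\section{The proof of Theorem \ref{stab}}

By \eqref{expansion}, $|U'|\le CU$. So $a\mapsto U_a^q$ is $C^1$ with values in $L^{p'}$, and $a\mapsto U_a=\G(U_a^q)$ is $C^1$ with values in $H_\alpha$. Its directional derivatives at $a=0$ are the functions $Z_e$, which therefore solve \eqref{lin}.

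Note that $C_\alpha=\|U\|_p^{p-2}$. If $\langle U,v\rangle_\alpha=\int U^qv=0$, Taylor expansion gives
\begin{equation}\label{taylor}
\begin{gathered}
\|U+v\|_\alpha^2-C_\alpha\|U+v\|_p^2=\mathcal E(v)+o(\|v\|_\alpha^2),\\
\mathcal E(v):=\|v\|_\alpha^2-q\int U^{q-1}v^2 .
\end{gathered}
\end{equation}
In particular, $\mathcal E(v)\ge0$ for all such $v$.

\subsection{Nondegeneracy}
Let $\phi$ solve \eqref{lin} and be orthogonal to all $Z_e$ in $L^2(U^{q-1}dV)$. We must show that $\phi=0$.

\emph{Step 1: $\phi$ is radial.} Fix $e\neq0$, and let $\psi$ be the odd part of $\phi$ under the reflection in $e^\perp$. As in \eqref{reflect}, on $\Sigma=\{e\cdot x>0\}$ we have
$$\psi(x)=q\int_\Sigma K(x,y)U^{q-1}(y)\psi(y)\,dV_y$$
with a positive symmetric kernel $K$. The function $-Z_e\ge0$ satisfies the same equation, so it is positive on $\Sigma$. We integrate the inequality $|\psi|\le q\int_\Sigma KU^{q-1}|\psi|$ against $-Z_eU^{q-1}$ and obtain equality. Hence $\psi$ does not change sign on $\Sigma$. But $\int_\Sigma\psi Z_eU^{q-1}=0$, so $\psi=0$. Since $e$ is arbitrary, $\phi$ is radial.

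\emph{Step 2: reduction to a monotone quotient.} The function $\phi$ is smooth, and for $2<r\le p$ interior estimates give $|\phi(x)|^r\le C\int_{\rho(x,y)<1}|\phi|^rdV_y$. Averaging over spheres, we get $\phi=O(e^{-(n-1)\rho/r})$. Taking $r$ near $2$ shows that $U^{q-1}\phi\in\C$. By Lemma \ref{asym}, $h=\phi/U$ is bounded and $h'$ decays exponentially.

For bounded continuous radial $g$, put $Tg=U^{-1}\G(U^qg)$. Then $T1=1$ and $h=qTh$. The operator $T$ is symmetric with respect to $d\sigma=U^pdV$. By Lemma \ref{ratio} it preserves nonincreasing functions.

Suppose that $h$ is not constant. Define
$$h_*(\rho)=c_0-\int_0^\rho|h'(s)|\,ds,$$
with $c_0$ chosen so that $\int h_*\,d\sigma=0$. The functions $h_*\pm h$ are nonincreasing, and hence so are $qTh_*\pm h$. This means that $q(Th_*)'\le-|h'|=h_*'$. Thus $g=qTh_*-h_*$ and $Th_*$ are both nonincreasing with $\sigma$-mean zero, and $Th_*$ is not constant. By Chebyshev's integral inequality, $\int g\,Th_*\,d\sigma>0$ unless $g=0$. However, $v=\G(U^qh_*)=U\,Th_*$ is orthogonal to $U$, so
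$$0\le\mathcal E(v)=\int h_*Th_*\,d\sigma-q\int(Th_*)^2d\sigma=-\int g\,Th_*\,d\sigma .$$
Hence $g=0$, that is, $\phi_*=Uh_*$ also solves \eqref{lin}.

\emph{Step 3: the Pohozaev identity.} The function $\phi_*$ is smooth by elliptic regularity. Since $p\beta=n$,
$$U^qD\phi_*+qU^{q-1}\phi_*DU=\operatorname{div}(U^q\phi_*X),$$
and this has integral zero. So $\Q(U,\phi_*)=0$ by Lemma \ref{green}. With $c=\lim_{\rho\to\infty}h_*$ we obtain
$$0=\Q(U,\phi_*)-c\,\Q(U,U)=\int U^2(h_*-c)\cosh\rho\,dV.$$
As $h_*\ge c$, the function $h_*$ is constant, a contradiction. Therefore $h$ is constant, and $h=qTh$ gives $h=0$.

\subsection{Stability}
We follow the scheme of \cite{BE}. The form $\int U^{q-1}v^2$ is weakly continuous on $H_\alpha$, because $U^{q-1}\in L^{n/2k}$ and $H_\alpha\subset L^p\cap H^k_{loc}$. Suppose that $v\perp U$ and $\mathcal E(v)=0$. Then $Av-qU^{q-1}v$ is a multiple of $U^q$, and pairing with $U$ shows that this multiple is zero. So $v=Z_e$ for some $e$. It follows that there is $\kappa_0>0$ with
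\begin{equation}\label{gap}
\mathcal E(v)\ge\kappa_0\|v\|_\alpha^2\quad\text{whenever $v$ is orthogonal to $U$ and to all $Z_e$.}
\end{equation}

The infimum defining $d(u)$ is attained, since $\langle u,U_a\rangle_\alpha=\int uU_a^q\to0$ as $\rho(a,0)\to\infty$. After an isometry, we may thus write $u=cU+v$ with $\|v\|_\alpha=d(u)$ and $v\perp U$. If $c\ne0$, then $v$ is also orthogonal to all $Z_e$. By H\"older's inequality applied to $\int U^qu$, we have $\|u\|_p\ge|c|\|U\|_p$. This gives the upper bound in the theorem.

Suppose that the lower bound fails. Then there are $u_m$ with $\|u_m\|_\alpha=1$ and $d(u_m)>0$ such that
$$\|u_m\|_\alpha^2-C_\alpha\|u_m\|_p^2=o(d(u_m)^2).$$
By Proposition \ref{compact} and Theorem \ref{main}, $d(u_m)\to0$. After isometries and multiplication by constants, we may assume that $u_m=U+v_m$, where $\|v_m\|_\alpha=d(u_m)\to0$ and $v_m$ is orthogonal to $U$ and to all $Z_e$. This contradicts \eqref{taylor} and \eqref{gap}, and Theorem \ref{stab} is proved. \qed

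\end{document}
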